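\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\tef}{transcendental entire function}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}

\begin{document}

\title[Eremenko's conjecture and zeros on rays]{Eremenko's conjecture for functions with zeros on rays: the role of symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nicks, Rippon and Stallard proved that the escaping set of a real {\tef} of finite order with only real zeros is a spider's web if the iterated minimum modulus tends to infinity. We remove the restriction on the order and allow finitely many non-real zeros. We then show that symmetry is essential. For any two rays from the origin, we construct a function of finite order, with all its zeros on these rays, whose iterated minimum modulus tends to infinity and whose escaping set has a singleton component. In particular, Eremenko's conjecture fails for such a function of order~1 with only real zeros.
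\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a {\tef}, with iterates $f^n$. Eremenko \cite{E} conjectured that the \emph{escaping set}
\[
I(f)=\{z:f^n(z)\to\infty\text{ as }n\to\infty\}
\]
has no bounded components. Mart\'i-Pete, Rempe and Waterman \cite{MRW} showed that this is false in general, but it is true for many natural classes of functions; see the survey \cite{BR}. In particular, it holds if $I(f)$ is a \emph{spider's web}. This means that $I(f)$ is connected and contains the boundaries of an increasing sequence of bounded simply connected domains that exhaust~$\C$.

Write $M(r)=M(r,f)$ and $m(r)$ for the maximum and minimum of $|f|$ on $\{|z|=r\}$, and $M^n$, $m^n$ for the iterates of these functions. Osborne, Rippon and Stallard \cite{ORS} studied the condition
\begin{equation}\label{mm}
m^n(r)\to\infty\text{ as }n\to\infty,\quad\text{for some }r>0.
\end{equation}
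They asked when it forces $I(f)$ to be a spider's web and the Fatou components of $f$ to be bounded \cite[Question~1.4]{ORS}. Call $f$ \emph{real} if $f(\R)\subset\R$. Nicks, Rippon and Stallard \cite{NRS2} gave the following partial answer.

\begin{theoremA}
If a real {\tef} $f$ of finite order has only real zeros and satisfies \eqref{mm}, then $I(f)$ is a spider's web.
\end{theoremA}

One would like to delete both `real' and `of finite order' from this statement. Our first result shows that the second deletion is possible.

\begin{theorem}\label{SW}
Let $f$ be a real {\tef} with at most finitely many non-real zeros. If \eqref{mm} holds, then $I(f)$ is a spider's web and every Fatou component of $f$ is bounded.
\end{theorem}

Our main result shows that the first is not, even if we ask only for the conclusion of Eremenko's conjecture.

\begin{theorem}\label{counter}
Let two rays from the origin meet at the angle $2\alpha\in(0,\pi]$. There is an entire function $f$ of order $\pi/(2(\pi-\alpha))$, with all its zeros on these rays, such that \eqref{mm} holds and $I(f)$ has a component consisting of a single point. If the rays are $\arg z=\pm\alpha$, then $f$ can be chosen to be real.

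In particular, Eremenko's conjecture fails for a function of order~1 which has only real zeros and satisfies \eqref{mm}.
\end{theorem}

Since we may conjugate by $z\mapsto-z$, these theorems determine exactly the systems of rays to which Theorem~A extends.

\begin{corollary}
Let $\mathcal S$ be a union of rays from the origin, symmetric in $\R$. Consider the real {\tef}s that satisfy \eqref{mm} and have all their zeros in $\mathcal S$. The following are equivalent:
\begin{itemize}
\item[(a)] for all these functions, $I(f)$ is a spider's web;
\item[(b)] for all these functions, Eremenko's conjecture holds;
\item[(c)] $\mathcal S\subset\R$.
\end{itemize}
\end{corollary}

{\it Remarks.} 1. Theorem~\ref{counter} shows that the real axis cannot be widened in Theorem~A to a sector, however narrow. As its examples have finite order, it also gives a negative answer to \cite[Question~7.8]{BR}.

2. We do not settle the case of non-real functions whose zeros lie on a single ray.

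The restriction on the order is removed by the next result. It answers the question, raised in \cite[Section~4]{NRS2}, of whether \eqref{mm} must fail for functions of infinite order with only real zeros. Recall that $f$ has \emph{genus at most $q$} if $f=z^ne^Q\Pi$, where $Q$ is a polynomial of degree at most $q$ and $\Pi$ is a canonical product of genus at most~$q$.

\begin{theorem}\label{growth}
Let $f$ be a {\tef}.
\begin{itemize}
\item[(a)] If all but finitely many zeros of $f$ are real, then either $f$ has genus at most~1, or there is $c>0$ such that $\log m(r)\le-cr^2$ for all large $r$.
\item[(b)] If $f$ has infinite order and its zeros lie on finitely many rays from the origin, then $r^{-p}\log m(r)\to-\infty$ as $r\to\infty$, for every $p>0$.
\end{itemize}
\end{theorem}

The function $ze^{z^2}$ shows that the rate in (a) is sharp. For finite order and real zeros, the conclusion $m(r)\to0$ was proved in \cite{NRS2}. In case (b), it was known outside a set of logarithmic density zero, by a theorem of Miles \cite{Mi}.

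In Section~\ref{web} we deduce Theorem~\ref{SW} from Theorem~\ref{growth}, by the stretching and winding method of \cite{RS13,NRS1,NRS2}. Theorem~\ref{growth} is proved in Section~\ref{inf}.

Sections~\ref{rays}--\ref{single} contain the proof of Theorem~\ref{counter}. From \cite{MRW} (see also \cite{MRW2}, and \cite{EL} for the origin of the method) we take the idea of enclosing an escaping point in nested unbounded channels with non-escaping boundaries. The construction there uses Arakelyan's theorem, which gives no control of zeros, growth or minimum modulus. We instead perturb functions modelled on the example $2z(1+e^{-z})$ of \cite{ORS} by moving their zeros along the rays. To preserve \eqref{mm}, we make large perturbations only in annuli of bounded modulus. The main new step is to shorten an arbitrarily long channel until it fits into one such annulus.

\section{Spiders' webs in $I(f)$}\label{web}

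Put $\tilde m(t)=\max_{0\le r\le t}m(r)$ and, for large $R$,
\[
A_R(f)=\{z:|f^n(z)|\ge M^n(R)\text{ for }n\in\N\}.
\]
We need the following known results. Numbered references to \cite{NRS2} are to its 2018 arXiv version.

\begin{lemma}\label{known}
Let $f$ be a {\tef}.
\begin{itemize}
\item[(a)] Condition \eqref{mm} holds if and only if $\tilde m(t)>t$ for all large $t$ \cite[Theorem~2.1]{ORS}.
\item[(b)] For all large $r$ and all $c>1$, we have $M(r^c)\ge M(r)^c$; see \cite[Lemma~2.6]{NRS2}.
\item[(c)] For all large $R$, some unbounded component of $A_{R/2}(f)$ meets $\{|z|<R\}$ \cite[Lemma~4.4]{RS13}.
\item[(d)] Suppose that $a_n$ increases to $\infty$, that $a_{n+1}\le M(a_n)$, and that $\{|z|<a_1\}$ contains a periodic cycle. If the complement of $\{z:|f^n(z)|\ge a_n\text{ for }n\in\N\}$ has a bounded component, then $I(f)$ is a spider's web; see \cite[Theorem~1.4]{V} and \cite[Lemma~4.5]{RS13}.
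\end{itemize}
\end{lemma}

The next result is \cite[Theorem~2.1]{NRS1}, in the form given in \cite[Theorem~2.2]{NRS2}.

\begin{theorem}\label{wind}
Let $g$ be a real {\tef} of genus at most~1 with only real zeros. Let $s$ be sufficiently large, and let $a>0$ satisfy $\log s\ge64/a^2+80\pi/a$. Suppose that a curve in $\{\Imag z\ge0\}$ meets $\{|z|=s\}$ and $\{|z|=s^{1+a}\}$, and that $1/M(s,g)\le|g|\le M(s,g)$ on it. Then $\arg g$ changes by at least $(10\pi)^{-1}\log M(s,g)\log s^a$ along some subcurve.
\end{theorem}

Now let $f$ satisfy the hypotheses of Theorem~\ref{SW}. By Theorem~\ref{growth}(a), we have $f=Pg$, where $P$ is a real polynomial and $g$ is as in Theorem~\ref{wind}. For large $t$, put
\[
\tau(t)=t\exp(-30\sqrt{\log t}),\qquad\sigma(t)=M^{-1}(\tau(t)).
\]
A \emph{$t$-curve} is a curve in $\{\sigma(t)\le|z|\le t\}$ that meets both boundary circles.

\begin{lemma}\label{step}
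Let $t$ be large, let $\gamma$ be a $t$-curve and put $T=\max_\gamma|f|$. Then $T\ge\tilde m(t)$, and either
\begin{itemize}
\item[(a)] $f(\gamma)$ contains a $T$-curve, or
\item[(b)] $f(\gamma)$ lies in $\{|w|>\sigma(T)\}$ and meets both halves of the real axis.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $r\le t$ with $m(r)=\tilde m(t)$. Since $M(r)>t$, we have $r>\sigma(t)$. So $\gamma$ meets $\{|z|=r\}$, and $T\ge\tilde m(t)$.

Suppose that (a) and (b) both fail. Then $|f|>\sigma(T)$ on $\gamma$, and $f(\gamma)$ omits a half-axis. Write $\lambda=\log t$ and $\tau=\tau(t)$. As $\min_\gamma|f|\le\tau$, we have $\tau(T)<M(\tau)$. It follows that
\[
\log T\le(1+\lambda^{-1/2})\log M(\tau).
\]
Indeed, otherwise $\log T\ge10^4\lambda$, and so
\[
\log\tau(T)\ge(1-0.3\lambda^{-1/2})\log T>\log M(\tau).
\]
Put $s=t\exp(-10\sqrt\lambda)$. Lemma~\ref{known}(b) now gives $T\le M(s/e)\le M(s)/2$.

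Take a subcurve of $\gamma$ that lies in $\{s\le|z|\le t\}$ and crosses this annulus. Reflect its parts in the lower half-plane to obtain a curve $\gamma'$ in $\{\Imag z\ge0\}$. On $\gamma'$ we have $M(s,P)/2\le|P|\le M(s^2,P)$ and $1\le|f|\le M(s)/2$. Hence $1/M(s,g)\le|g|\le M(s,g)$ there.

If $s^{1+a}=t$, then $a\ge10/\sqrt{\log s}$, so Theorem~\ref{wind} applies. Thus the oscillation of $\arg g$ on $\gamma'$ tends to $\infty$ with $t$. But $f(\gamma')$ omits a half-axis, so this oscillation is at most $2\pi+(\deg P+1)\pi$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SW}]
Fix a periodic cycle, take $t_0$ large and put $a_n=M^{-3}(\tilde m^n(t_0))$. This sequence satisfies the hypotheses of Lemma~\ref{known}(d). Note that $\sigma(t)/2\ge M^{-3}(t)$ for large $t$. We show that each $t_0$-curve $\gamma_0$ contains a point $z$ with
\begin{equation}\label{rate}
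|f^n(z)|\ge a_n,\quad\text{for }n\in\N.
\end{equation}

As long as case (a) of Lemma~\ref{step} occurs, we obtain $t_{n+1}$-curves $\gamma_{n+1}\subset f(\gamma_n)$, where $t_{n+1}=\max_{\gamma_n}|f|\ge\tilde m^{n+1}(t_0)$. If this continues for ever, then by compactness some $z\in\gamma_0$ has $f^n(z)\in\gamma_n$ for all $n$. This gives \eqref{rate}.

Otherwise case (b) occurs for some $\gamma_n$. With $R=\sigma(t_{n+1})$, the union of $f(\gamma_n)$ and its reflection separates $\{|w|\le R\}$ from $\infty$. Since $A_{R/2}(f)$ is symmetric, it meets $f(\gamma_n)$, by Lemma~\ref{known}(c). Choose $z$ with $f^j(z)\in\gamma_j$ for $j\le n$ and $f^{n+1}(z)\in A_{R/2}(f)$. Then \eqref{rate} holds, because $M^j(R/2)\ge M^j(a_{n+1})\ge a_{n+1+j}$.

The set where \eqref{rate} fails is open. Its components that meet the cycle contain no $t_0$-curve, so they are bounded. Hence $I(f)$ is a spider's web.

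Finally, suppose that $U$ is an unbounded Fatou component. Then no Fatou component is multiply connected \cite[Theorem~3.1]{Ba}. Take $t_0$ large and $\gamma_0\subset U$. Case (b) never occurs, since the Fatou set is symmetric and would then contain a continuum surrounding a Julia point. So all the curves $\gamma_n$ exist, and $f^n\to\infty$ locally uniformly in $U$. Harnack's inequality for $\log|f^n|$ now gives $\log t_n=O(\log\sigma(t_n))$. This is impossible, as $t_n\ge M(\sigma(t_n))$.
\end{proof}

\section{Functions of infinite order}\label{inf}

In this section we prove Theorem~\ref{growth}. As in \cite{EFH,Mi}, we use the Fourier coefficients of $\log|f|$ and simultaneous approximation of the directions of the rays. Put
\[
\mu(r)=\frac1{2\pi}\int_0^{2\pi}\log^+\frac1{|f(re^{i\theta})|}\,d\theta\le\log^+\frac1{m(r)}.
\]

\begin{lemma}\label{fourier}
Suppose that all but finitely many zeros of $f$ lie on the rays $\arg z=\theta_j$, $1\le j\le J$. Let $P\ge0$ be a trigonometric polynomial of degree $q\ge1$ such that
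\begin{equation}\label{P}
\Real P(\theta_j+iy)\le-2\sinh^2(qy/2),\quad\text{for }y\ge0,\ 1\le j\le J.
\end{equation}
If $\liminf_{r\to\infty}\mu(r)/r^q=0$, then $f$ has genus at most $q-1$.
\end{lemma}

\begin{proof}
We may assume that $f(0)=1$, and write $\log f=\sum c_lz^l$ near $0$. For $l\ge1$, the Poisson--Jensen formula gives
\[
\frac1{2\pi}\int_0^{2\pi}\log|f(re^{i\theta})|e^{-il\theta}\,d\theta=\frac{c_lr^l}2+\sum_{|a|<r}e^{-il\arg a}\,\frac{\sinh(l\log(r/|a|))}{l},
\]
where $a$ runs through the zeros. Together with Jensen's formula, this yields
\[
\frac1{2\pi}\int_0^{2\pi}\log|f(re^{i\theta})|P(\theta)\,d\theta=O(r^q)+\sum_{|a|<r}\int_0^{\log(r/|a|)}\Real P(\arg a+iy)\,dy.
\]
The left-hand side is at least $-\mu(r)\max_\R P$, and the zeros off the rays contribute $O(r^q)$. So, by \eqref{P},
\[
\sum_{|a|<r}r^{-q}\int_0^{\log(r/|a|)}\sinh^2(qy/2)\,dy=O(1)
\]
along a sequence of values of $r$ on which $\mu(r)=o(r^q)$. Each term tends to $|a|^{-q}/(4q)$, so $\sum|a|^{-q}<\infty$ by Fatou's lemma.

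Thus $f=e^Q\Pi$, where $Q$ is entire and $\Pi$ is a canonical product of genus at most $q-1$. In Nevanlinna's notation, $T(r,\Pi)$ and $N(r,0,f)$ are $o(r^q)$. Along our sequence, $T(r,f)=N(r,0,f)+\mu(r)=o(r^q)$, and hence $T(r,e^Q)=o(r^q)$. Therefore $Q$ is a polynomial of degree less than $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
For (a), apply the lemma with $q=2$ and $P(\theta)=2\sin^2\theta$.

For (b), it suffices to find polynomials $P\ge0$ of arbitrarily large degree that satisfy \eqref{P}. By Dirichlet's theorem, there are arbitrarily large $q$ such that each $q\theta_j$ is within $\eps=2\pi q^{-1/J}$ of $2\pi\Z$. Take the $q$ points $2\pi l/q$ modulo $2\pi$, and for each $j$ replace the one nearest to $\theta_j$ by $\theta_j$. Call the resulting points $\phi_l$, and put
\[
P(\theta)=\prod_l4\sin^2\frac{\theta-\phi_l}2.
\]
Fix $j$ and number the points so that $\phi_0=\theta_j$ and $|\phi_l-\theta_j-2\pi l/q|\le2\eps/q$. If all these differences were zero, then $P(\theta_j+iy)$ would equal $-4\sinh^2(qy/2)$. Since $\cot((x+iy)/2)=O(1/\dist(x,2\pi\Z))$, we obtain
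\[
P(\theta_j+iy)=-4\sinh^2(qy/2)\exp(O(\eps\log q)),
\]
uniformly in $y$. As $\eps\log q\to0$, this gives \eqref{P} for large $q$.
\end{proof}

\section{Functions with zeros on two rays}\label{rays}

After conjugating by a rotation, we may assume that the rays in Theorem~\ref{counter} are $\arg z=\pm\alpha$. Put
\[
\rho=\frac{\pi}{2(\pi-\alpha)}\in(1/2,1],\qquad y_0=3\alpha/4,\qquad\beta=3\pi/4.
\]
We use the coordinate $\zeta=x+iy=\log z$, and identify the strip $0<y<\pi$ with the upper half-plane. In this section, positive constants $c$, $C$ depend only on $\alpha$ unless stated otherwise. Let
\[
\omega=(-z)^\rho=e^{\rho(\zeta-i\pi)},\quad\text{so that}\quad\Real\omega=e^{\rho x}\sin\rho(y-\alpha).
\]

Let $h$ and $g$ be holomorphic in the strip, and continuous with their derivatives on its closure. We call $(h,g)$ \emph{admissible} if
\begin{gather}
h\text{ is real on }y=0,\quad g\text{ is real on }y=\pi,\quad\Real h=\Real g\text{ on }y=\alpha,\label{ad1}\\
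|h|+|h'|+|g|+|g'|\le\tfrac1{20}\min\{e^{\rho x},e^{x/8}\}.\label{ad2}
\end{gather}
Put $\psi=\omega+g-h$. Then $\Real\psi$ has the sign of $y-\alpha$, and
\begin{equation}\label{psi}
|\Real\psi|\ge\tfrac14e^{\rho x}|y-\alpha|,\qquad|\psi|,\,|\psi'|\le2e^{\rho x}.
\end{equation}

\begin{lemma}\label{exist}
For each admissible pair and each $\Lambda>0$, there is a real entire function $f$ of order $\rho$, with all its zeros on the two rays, such that in the upper half-plane
\[
f=A+B,\qquad A=e^{\zeta+\Lambda+\omega+g+E},\qquad B=e^{\zeta+\Lambda+h+E}.
\]
Here $E$ is holomorphic and $|E|\le C/(1+e^x)$. The functions $E$ and $f$ depend continuously on $(h,g)$, with respect to locally uniform convergence.
\end{lemma}

\begin{proof}
For real $z=t$, let $\vartheta(t)$ be the principal argument of $1+e^\psi$ if $t>0$, and of $1+e^{-\psi}$ if $t<0$. By \eqref{ad1}, $(e^h+e^{\omega+g})e^{-i\vartheta}$ is real on $\R$. By \eqref{psi}, $\vartheta$ tends to $0$ at $0$ and $\pm\infty$, and $|\vartheta'(t)|\le C|t|^{\rho-1}\exp(-c|t|^\rho)$. Hence
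\[
E=-\frac1\pi\int_\R\frac{\vartheta(t)}{t-z}\,dt
\]
is continuous on the closed half-plane and satisfies the stated bound, and $\Imag E=-\vartheta$ on $\R$. So $A+B$ is real on $\R$ and extends by reflection to an entire function $f$.

Since $f=B(1+e^\psi)$, the zeros lie on the rays. The order is $\rho$, by \eqref{ad2} and because $\log|f(-r)|\sim r^\rho$. Continuity follows from dominated convergence and Vitali's theorem.
\end{proof}

For $|y|<\alpha$, let $F(\zeta)$ be the branch of $\log f(e^\zeta)$ that is real on $\R$. Extending $h$ by reflection, we have
\begin{equation}\label{F}
F(\zeta)=\zeta+\Lambda+h(\zeta)+O(e^{-x}),\quad\text{for }|y|\le15\alpha/16,
\end{equation}
uniformly over admissible pairs. In contrast, for large $x$,
\begin{equation}\label{big}
\log|A|\ge ce^{\rho x}\quad\text{and}\quad\log|A/B|\ge ce^{\rho x},\quad\text{for }y\ge\beta.
\end{equation}

\begin{lemma}\label{minmod}
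Suppose that every interval of length $W$ contains a unit interval $I$ such that $|h|\le1$ for $x\in I$, $0\le y\le\beta$. If $\Lambda$ is sufficiently large, depending only on $\alpha$ and $W$, then $f$ satisfies \eqref{mm}.
\end{lemma}

\begin{proof}
Far to the right, each such $I$ contains a point $x$ with $\Imag\psi(x+i\alpha)\in2\pi\Z$. By \eqref{psi}, for this $x$ and all $y$,
\[
\dist(\Imag\psi,2\pi\Z)\le8|\Real\psi|,
\]
and so $|1+e^\psi|\ge c$. With \eqref{big}, this gives $m(e^x)\ge ce^{x+\Lambda}$. Thus $\tilde m(r)\ge ce^{\Lambda-W}r$ for large $r$, and Lemma~\ref{known}(a) applies.
\end{proof}

The next lemma supplies admissible pairs. Let $\mathcal H$ be the algebra of functions that are holomorphic for $|y|<5$, real on $\R$, and satisfy
\[
\|h\|=\sup_{|y|\le4}e^{x^2}|h(\zeta)|<\infty.
\]
Let $S=\{|y|\le\beta\}$. Call a closed set $K\subset S$ \emph{suitable} if it is symmetric in $\R$, the set $S\setminus K$ is bounded, and each component of $S\setminus K$ meets $\partial S$.

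\begin{lemma}\label{approx}
\begin{itemize}
\item[(a)] For each $h\in\mathcal H$ there is $g$ such that, for $X>0$, the pair $(h(\zeta-X),g(\zeta-X))$ satisfies \eqref{ad1}, and satisfies \eqref{ad2} with $1/20$ replaced by $C\|h\|e^{-X/8}$.
\item[(b)] Let $K$ be suitable. Let $h_0$ be continuous on $K$ and holomorphic in its interior, with $h_0(\bar\zeta)=\overline{h_0(\zeta)}$ and $e^{\zeta^2}h_0\to0$ at $\infty$. Then for each $\eps>0$ there is $h\in\mathcal H$ with $|h-h_0|\le\eps e^{-x^2}$ on $K$.
\item[(c)] Let a suitable set be the disjoint union of closed symmetric sets $K_0$ and $K_1$, with $K_1$ compact. For $X\ge1$ there is $\chi_X\in\mathcal H$ with $\|\chi_X\|\le e^{O(\sqrt X)}$ such that $|\chi_X|\le e^{-\sqrt X-x^2}$ on $K_0$ and $|\chi_X-1|\le e^{-\sqrt X}$ on $K_1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $h(\zeta)=\int_\R\hat h(t)e^{it\zeta}\,dt$. Then $\hat h$ is entire, and $|\hat h(t)|\le C\|h\|e^{-4|\Real t|}$ for $|\Imag t|\le2$. The function
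\[
g(\zeta)=\int_\R\hat h(t)\frac{\cosh\alpha t}{\cosh(\pi-\alpha)t}\,e^{it(\zeta-i\pi)}\,dt
\]
satisfies \eqref{ad1}. Moving the contour to $\Imag t=\pm2\rho$, across the simple poles at $\pm i\rho$, gives $|g|+|g'|\le C\|h\|e^{-\rho|x|}$. The same bound holds for $h$. Finally, $e^{-\rho|x-X|}\le e^{-X/8}\min\{e^{\rho x},e^{x/8}\}$.

(b) The map $t=\tanh(\zeta/8)$ takes $\{|y|<2\pi\}$ conformally onto the unit disc. The compact set $t(K)\cup\{\pm1\}$ has connected complement. By Mergelyan's theorem, $e^{\zeta^2}h_0$ is a uniform limit on $K$ of polynomials $P(t)$, which we may take to be real. Put $h=e^{-\zeta^2}P(t)$.

(c) By (b), choose $\chi\in\mathcal H$ with $|\chi|\le e^{-x^2}/100$ on $K_0$ and $|\chi-1|\le1/100$ on $K_1$. Let
\[
P_n(s)=c_n\int_0^s(t(1-t))^n\,dt,
\]
where $c_n\le(2n+1)4^n$ is chosen so that $P_n(1)=1$. Then $|P_n(s)|\le e^{-n}|s|$ for $|s|\le1/100$, and $P_n(1-s)=1-P_n(s)$. Take $\chi_X=P_n(\chi)$ with $n=\lceil\sqrt X\rceil$.
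\end{proof}

We also need to control $f$ on certain half-strips that cross the upper ray. Choose a smooth function $\kappa\le0$ on $[0,\pi)$ such that $\kappa=0$ on $[0,\alpha/16]$ and $\kappa(y)=\rho^{-1}\log\sin\rho(\pi-y)$ on $[\alpha/8,\pi)$. Put
\[
u=x+\kappa(y),\qquad v=-\Imag\omega,
\]
so that $v=e^{\rho u}$ for $y\ge\alpha/8$. For $y\ge\alpha/2$, we have $|\Imag g|\le(\pi-y)e^{x/8}$ and $v\ge c(\pi-y)e^{\rho x}$. Hence the continuous argument of $A$ satisfies
\begin{equation}\label{arg}
\arg A=-v+O(1+v^{1/4}),\quad\text{for }\alpha/2\le y<\pi.
\end{equation}
For $0<w\le\alpha/8$, define
\begin{align*}
Z(a,w)&=\{|u-a|<w,\ y_0-w<y<\pi\},\\
Z^*(a,w)&=\{|u-a|<w,\ 0<y<\pi\}\cup\{0<y<\alpha/8\},\\
\Omega(a)&=\{|u-a|\le1/2,\ \alpha/2\le y\le\beta\},\\
R(a,w)&=\{|u-a|\le w,\ y_0\le y\le\beta\}.
\end{align*}
The \emph{base point} of the box $R(a,w)$ is the point where $u=a$ and $y=y_0$. By \eqref{big}, $f(z)\to\infty$ as $z\to\infty$ in $Z(a,w)$.

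\begin{lemma}\label{barrier}
There is $C_0=C_0(\alpha)\ge1$ with the following property. Let $a$ be large, depending only on $\alpha$ and $\Lambda$. Suppose that $\eps\ge e^{-a/4}$, $w+3C_0\eps\le\alpha/8$, $s\in\{0,-1\}$, and $|h-s|\le\eps$ on $\Omega(a)$. Put $a'=a+\Lambda+s$. Then there is an open set $V$ with
\[
Z(a,w+C_0\eps)\subset V\subset Z(a,w+3C_0\eps)
\]
such that
\begin{itemize}
\item[(a)] points of $\Omega(a)\setminus V$ with $y\le7\alpha/8$ are mapped by $f$ outside $Z(a',w)$;
\item[(b)] points of $\partial V$ with $y\ge7\alpha/8$ are mapped by $f$ outside $Z^*(a',w)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\theta_\pm$ within $2\pi$ of $\exp(\rho(a\pm(w+2C_0\eps)))$, with $e^{-i\theta_\pm}=\pm e^{i\alpha/4}$. Let
\[
V=\{\theta_-<-\arg A<\theta_+,\ y_0-w-C_0\eps<y<\pi\}.
\]
Since $\eps e^{\rho a}\ge e^{\rho a/2}$, the inclusions follow from \eqref{arg}. Part (a) follows from \eqref{F} if $C_0$ is large enough.

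At a point as in (b), we have
\[
f=B\pm te^{i\alpha/4}\ \text{ with }t>0,\qquad\pm(u-a)\ge w+C_0\eps,
\]
for one choice of sign. Suppose first that $y\ge\beta$. Then \eqref{big} shows that $f$ lies in the lower half-plane, or has argument close to $\alpha/4$ and $u(f)>a'+1$.

If $y\le\beta$, then $\log B=\zeta+\Lambda+s+O(\eps)$. So $\alpha/2<\arg B<\pi$ and $\pm(u(B)-a')\ge w$, provided that $C_0$ is large. Consider the part in the upper half-plane of the line through $B$ with direction $e^{i\alpha/4}$. On it, $y>\alpha/4$, and the derivative of $v$ in this direction is
\[
\rho|z|^{\rho-1}\sin\bigl(\alpha/4+(1-\rho)(\pi-y)\bigr)>0.
\]
Hence $f\notin Z^*(a',w)$.
\end{proof}

Let $D$ be a closed disc in the upper half-plane. We say that a curve is \emph{outgoing from $D$} if it starts at the point $z_D$ of $D$ farthest from $0$, lies in $\{\Imag z>0,\ |z|\ge|z_D|\}$, and is either compact or tends to $\infty$.

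\begin{lemma}\label{exit}
Let $D$ have centre $d$ and radius $\varrho$, and let $a$ be large, depending only on $\alpha$, $\Lambda$, $D$ and $w$. Suppose that $|B-d|\le\varrho/4$ on $R(a,w)$, and let $\Gamma$ be outgoing from $D$. Then there is a curve in $\{|u-a|<w,\ y_0\le y<\pi\}$ that starts at the base point, and consists of a part mapped by $f$ into $D$ followed by a lift of $\Gamma$. If $\Gamma$ is extended, then this curve can be extended accordingly.
\end{lemma}

\begin{proof}
On the bottom side of the box, $|A|<\varrho/4$. Follow the curve $u=a$ upwards from the base point to the first point where $f\in\partial D$. From there, lift an arc of $\partial D$ ending at $z_D$, followed by $\Gamma$. Along this path, $|z-d|\ge\varrho$ and $\arg(z-d)$ oscillates by at most $4\pi$, since $\Gamma$ omits the ray from $d$ through~$0$.

While the lift remains in $\{|u-a|\le w,\ y\ge y_0\}$, we have $|A|\ge3\varrho/4$ and $|B-d|\le|A|/3$ on it, by the hypothesis and \eqref{big}. So it does not reach the bottom side, and $\arg A$ oscillates on it by at most $5\pi$. By \eqref{arg}, it satisfies $|u-a|<w/2$. As $f\to\infty$ in the half-strip, the whole path can be lifted.
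\end{proof}

\section{Shortening a channel}\label{con}

In this section we construct the function in Theorem~\ref{counter}. The idea is as follows. The map $F$ is close to translation by $\Lambda$, but Lemmas~\ref{minmod} and~\ref{approx} allow us to alter it freely in `windows' of bounded width that reach the top of $S$. A slowly rising arc lies above its translates to the right. We can therefore pull back its front end by one unit in a window that its other iterates avoid. After many such steps the whole arc fits into one window, from which we return it to a fixed neighbourhood of the origin.

Put $W=21+\max_{[0,\beta]}|\kappa|$, and fix $\Lambda\ge20$ as in Lemma~\ref{minmod}. Let $\eta_k=100^{-k}\alpha$. Starting from $h_1=g_1=0$, we construct admissible pairs $(h_k,g_k)$, where $h_k$ is a finite sum of translates of members of $\mathcal H$. The corresponding functions $f_k$ and $F_k$ will satisfy
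\begin{equation}\label{lane}
\sum_{n\ge-5}\ \sup_{\substack{n\le x-x_0\le n+1\\|y|\le10\eta_k}}\bigl(|F_k(\zeta)-\zeta-\Lambda|+|F_k'(\zeta)-1|\bigr)<\frac1{100}.
\end{equation}
We fix $x_0>0$ so that this holds for $k=1$.

By \eqref{lane}, orbits that start in $\{x>x_0-5,\ |y|<5\eta_k\}$ remain in $\{|y|<10\eta_k\}$. On this half-strip the limit
\[
L_k=\lim_{n\to\infty}(F_k^n-n\Lambda)
\]
exists, is real on $\R$, and satisfies
\[
L_k\circ F_k=L_k+\Lambda,\qquad|L_k-\zeta|<1/100,\qquad|L_k'-1|<1/50.
\]
In particular, $L_k$ is univalent there. By \eqref{F}, the limit also exists for $|y|\le9\alpha/10$ and large $x$, where $L_k=\zeta+O(e^{-x})$.

Put $b_k(u)=\eta_k(2-e^{x_0-2-u})$, and consider the rising \emph{band}
\[
\mathcal B_k=\{u+ib_k(u+s):u>x_0-1,\ 0<s<1\}.
\]
Its lower and upper halves are given by $s<1/2$ and $s>1/2$. At the start of stage~$k$ we have the following data.
\begin{itemize}
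\item[(i)] A closed disc $D_k$ of the $z$-plane, lying in $\{|x-x_0|<1/2\}$, with $L_k(D_k)$ in the lower half of $\mathcal B_k$.
\item[(ii)] A smooth simple arc $J_k$, with $L_k(J_k)$ in the upper half of $\mathcal B_k$. It runs to the left from $x=x_0+k+9$, turns in $\{|x-x_0|<1/2\}$, and runs to the right as far as $x=x_0+k+13$. Outside the turning region, its two legs are graphs with slopes in $(-1,1)$.
\item[(iii)] If $k\ge2$, a compact set $C_k\subset\{x<x_0+k+12,\ 0<y<\alpha/16\}\setminus J_k$, and a disc $\Delta_k^*$ about the initial point of $J_k$.
\end{itemize}
For $k=1$ we choose any such data. At stage $k$, we first choose $D_{k+1}$ and $J_{k+1}$ satisfying (i) and (ii) for $k+1$, with $L=L_k$ in place of $L_{k+1}$. We then choose a large integer $\ell$, a small $\delta>0$ and a large integer $N=N_k$, in this order. Implied constants below do not depend on $\delta$ or $N$. We write $\nu_k=\sum_{i<k}(N_i+1)$.

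\subsection*{Step 1: the model}
Continue $L(J_k)$ to the right in the upper half of the band, and then turn it upwards, so that it ends with the piece
\[
\{u=x_0+\ell-1,\ \alpha/16\le y\le y_0\}.
\]
Call this smooth arc $\gamma^\ell$. Similarly, let $\sigma^\ell$ start at $L(z_{D_k})$, follow a curve on which $s$ is constant, and turn upwards along $u=x_0+\ell+1$ to the height $y_0$. The arcs are disjoint. Each turn takes place within $1/4$ of the relevant value of $u$, and the continuations are transverse to the lines $u=\text{const}$ until they become vertical. The arc $\hat\sigma_k=L^{-1}(\sigma^\ell)$ is outgoing from $D_k$.

We take $\ell$ so large that
\begin{equation}\label{far}
|f_k^n(z)|<e^{x_0+\ell},\quad\text{for }|z|\le k,\ n\le\nu_k.
\end{equation}
By increasing $\ell$, we can also make $e^{x}|h_k|$ and $|L-\zeta|$ as small as we wish for $x\ge x_0+\ell-2$ and the relevant values of $y$.

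Extend $(u,s)$ to smooth coordinates above the band, with $s$ depending only on $y$ for $y\ge\alpha/16$. For $13\le j\le\ell$, choose an increasing diffeomorphism $\varphi_j$ of $\R$ with $|\varphi_j(u)-u|\le1$ and
\[
\varphi_j(u)=\begin{cases}u-1,&|u-x_0-j|\le2,\\u,&|u-x_0-j|\ge4.\end{cases}
\]
Let $\gamma^{j-1}$ and $\sigma^{j-1}$ be the images of $\gamma^j$ and $\sigma^j$ under $(u,s)\mapsto(\varphi_j(u),s)$. Thus $\gamma^j$ and $\sigma^j$ end on $u=x_0+j-1$ and $u=x_0+j+1$, respectively, and nothing moves in $\{u\le x_0+9\}$. Put
\begin{align*}
O_j&=\{|u-x_0-j|<5,\ b_k(x_0+j-6)<y\le\beta\},\quad13\le j\le\ell,\\
O_*&=\{x_0-2<u<x_0+15,\ \eta_k/2<y\le\beta\}.
\end{align*}
Fix an integer $q$ with $q\Lambda>\ell+2W$, and put
\[
X=N\Lambda,\qquad n_j=N-q(j-12)\ \ (12\le j\le\ell),\qquad n_{\ell+1}=-1.
\]
The \emph{windows} of stage $k$ are the sets $O_j+n_j\Lambda$ and $O_*+X$, and their reflections. For $n_{j+1}<n\le n_j$, put
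\[
\gamma_n=\gamma^j+n\Lambda,\qquad\sigma_n=\sigma^j+n\Lambda,\qquad a_n=x_0+j-1+n\Lambda.
\]
Let $G_n$ be the union of $\gamma_n$, $\sigma_n$, $L(D_k)+n\Lambda$, $\Omega(a_n)$ and $\Omega(a_n+2)$.

The set $G_n$ meets the closure of $O_j+n_j\Lambda$ only when $n=n_j$. Indeed, at earlier times it lies to the left of this window. At later times it passes below the window or lies to its right, because $b_k$ is increasing and $\Lambda\ge20$. Similarly, $G_n$ meets the closure of $O_*+X$ only when $n=N$.

We now define model maps $\Psi_n$ near $G_n$, for $n<N$. If $n$ is none of the $n_j$, let $\Psi_n(\zeta)=\zeta+\Lambda$. If $n=n_j$, let $c(t)$ parametrise $\gamma_n$ or $\sigma_n$, slightly extended, and let $c_1(t)$ be the corresponding point of $\gamma_{n+1}$ or $\sigma_{n+1}$. For small real $r$, put
\[
\Psi_n(c(t)+irc'(t))=c_1(t)+irc_1'(t).
\]
This is a diffeomorphism near the arcs, with $\bar\partial\Psi_n=0$ on them. It extends as $\zeta+\Lambda$ near the part of $G_n$ outside the window, and as $\zeta+\Lambda-1$ near the two boxes.

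Remove the windows $O_j+n_j\Lambda$ from $S$. In each of them, put back the two boxes and the closed $\delta$-neighbourhood of $\gamma_{n_j}\cup\sigma_{n_j}$. Do the same in the lower half of $S$ by reflection, and call the result $K$. This set is suitable for small $\delta$: each leg enters a window at most once, transversally, and it ends either freely or in a box of its own. Define $h_0$ on $K$ to be $\Psi_{n_j}(\zeta)-\zeta-\Lambda$ in the $j$th window and $0$ outside these windows, symmetrically in $\R$. After translation by $-X$, neither $K$ nor $h_0$ depends on $N$.

In these translated coordinates, $e^{\zeta^2}\bar\partial h_0$ is $O(\delta)$ on $K$ and vanishes outside a subset of area $O(\delta)$. The Cauchy transform of its restriction to $K$ is therefore $O(\delta^{3/2})$, and it is continuous and tends to $0$ at $\infty$. Subtract this transform from $e^{\zeta^2}h_0$ and apply Lemma~\ref{approx}(b). We obtain $h^{(1)}\in\mathcal H$, independent of $N$, with
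\begin{equation}\label{h1}
h^{(1)}(\zeta-X)=h_0(\zeta)+O(\delta^{3/2})e^{-(x-X)^2},\quad\text{for }\zeta\in K.
\end{equation}

\subsection*{Step 2: the return}
In this step we work in $O_*$. Put $\delta'=\delta^{5/4}$ and
\[
U=\{\dist(\zeta,\gamma^{12})<3\delta'/4\}\cup Z(x_0+11,\alpha/16).
\]
For small $\delta$, the complement of $U$ in the $z$-plane is connected. Let $\xi$ be the part in $\{y\le y_0\}$ of the boundary of the $\delta'/2$-neighbourhood of $\gamma^{12}$. This is an arc that runs round $\gamma^{12}$ and has both ends on $y=y_0$. Let $\Delta^\circ$ be the disc of radius $\delta'/4$ about the initial point of $\gamma^{12}$.

Let $J$ be the initial part of $J_{k+1}$ that ends where $x=x_0+k+12$. Split $J$ into three consecutive arcs, with the middle one in $\{x<x_0+1\}$. Choose a diffeomorphism of $J$ onto a proper initial part of $\gamma^{12}$ that takes the first arc into $\Delta^\circ$ and the third into $\{u>x_0+10\}$. By applying Mergelyan's theorem to its derivative, we approximate this map in $C^1$ by a polynomial $\Pi$ that is univalent near $J$.

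Let $Q^*$ be a thin closed quadrilateral around $J$. It contains the initial point of $J$ in its interior, and its boundary meets $J_{k+1}$ only at the end of $J$, on its \emph{far side}. If $Q^*$ is thin enough, then $Q=\Pi(Q^*)$ lies inside $\xi$ and below $y=y_0$. Moreover, $Q$ is the union of three consecutive closed quadrilaterals with
\begin{equation}\label{Q}
Q_1\subset\Delta^\circ,\qquad\Pi^{-1}(Q_2)\subset\{x<x_0+1\},\qquad Q_3\subset\{u>x_0+10\}.
\end{equation}
Let $\partial'Q$ be the boundary of $Q$ without its open far side. Join the two far corners of $Q$ to the line $y=y_0$ by disjoint arcs $\xi_1$ and $\xi_2$. These are to lie inside $\xi$ and in $\{u>x_0+10\}$, and to meet $Q$ and this line only at their ends.

Take four disjoint narrow boxes $R(a,w)\subset Z(x_0+11,\alpha/16)$, whose base points are the ends of $\xi$, $\xi_1$ and $\xi_2$ on $y=y_0$. Take $R(x_0+13,\alpha/32)$ as a fifth box. Let $H$ be the closed $\delta$-neighbourhood of $L(D_k)\cup\sigma^{12}$. Let $K_1$ be the union of $\xi$, $\xi_1$, $\xi_2$, $Q$, $H$, the five boxes, and the reflections of these sets. Let $K_0$ be $S$ with $O_*$ and its reflection removed. Then $K_0\cup K_1$ is suitable.

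Write $d$ and $\varrho$ for the centre and radius of $D_{k+1}$. Define a continuous symmetric function $\Phi$ on $K_1$ as follows:
\begin{itemize}
\item $\Phi=\log d$ on $\xi$, on $H$ and on the boxes;
\item $\Phi=\Pi^{-1}$ on $Q$;
\item $\Phi$ maps $\xi_1$ and $\xi_2$ to paths from the far corners of $Q^*$ to $\log d$ in the connected set $\{x<x_0+k+13,\ 0<y<\alpha/16\}\setminus J_{k+1}$.
\end{itemize}
Let $C_{k+1}$ be a compact neighbourhood of $\Phi(\partial'Q\cup\xi_1\cup\xi_2)$ in this last set. Let $\Delta_{k+1}^*$ be a closed disc about the initial point of $J_{k+1}$, lying in the interior of $\Phi(Q_1)$.

Take $\eps\in(0,\delta^2)$ very small. By Lemma~\ref{approx}(b), there is $h^{(2)}\in\mathcal H$ that is within $\eps e^{-x^2}$ of $0$ on $K_0$, and of $\Phi-\zeta-\Lambda-h^{(1)}$ on $K_1$. With $\chi_X$ from Lemma~\ref{approx}(c), put
\[
h_{k+1}(\zeta)=h_k(\zeta)+(h^{(1)}+h^{(2)}-X\chi_X)(\zeta-X).
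\]
Define $g_{k+1}-g_k$ by Lemma~\ref{approx}(a). For large $N$, the increment satisfies \eqref{ad2} with $2^{-k}/20$ in place of $1/20$, so the new pair is admissible. The increment tends to $0$ locally uniformly as $N\to\infty$.

For the rest of this stage, $h$, $f$, $F$ and $B$ refer to the new pair. For $\zeta$ in the upper part of $K_1$, we have $\log B(\zeta+X)=\Phi(\zeta)+O(\eps)+o(1)$ as $N\to\infty$. We now translate all the sets in this step that lie in $O_*$, and also $U$, by $X$, keeping their names. For small $\eps$ and large $N$, \eqref{F} and Rouch\'e's theorem give
\begin{gather}
|B-d|<\varrho/4\text{ on the five boxes},\qquad f(\xi\cup H)\subset\operatorname{int}D_{k+1},\label{R1}\\
f(Q_1)\supset\Delta_{k+1}^*,\quad f(Q_2)\subset\{x<x_0+1\},\quad f(\partial'Q\cup\xi_1\cup\xi_2)\subset\operatorname{int}C_{k+1}.\label{R2}
\end{gather}
We take $N$ so large that Lemma~\ref{exit} applies to each box, with $D=D_{k+1}$.

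\subsection*{Step 3: the channels}
For $n<N$, choose $\eps_n$ strictly larger than the supremum of $|L\circ F-\Psi_n\circ L|$ on the union of two sets:
\begin{itemize}
\item the preimage under $L$ of the closed $\delta/2$-neighbourhood of $\gamma_n\cup\sigma_n\cup(L(D_k)+n\Lambda)$;
\item the part of $\Omega(a_n)$ where $y\le7\alpha/8$.
\end{itemize}
For large $N$, we can arrange that
\begin{equation}\label{err}
\sum_{n<N}\eps_n=O(\delta^{3/2}).
\end{equation}
To see this, note that $F-F_k-(h-h_k)$ is $O(e^{-x})$, and tends to $0$ locally uniformly as $N\to\infty$. If $n$ is none of the $n_j$, then the set in question avoids the windows. There $L\circ F_k=L+\Lambda$ and $h-h_k=O(\delta^{3/2})e^{-(x-X)^2}$. At the times $n_j$ we use \eqref{h1}, together with the fact that $L-\zeta$ and $F_k-\zeta-\Lambda$ tend to $0$ near the windows as $N\to\infty$.

Put $\lambda_n=1$ if $n$ is none of the $n_j$. Otherwise, let $\lambda_n=O(1)$ be a bi-Lipschitz constant for $\Psi_n$ near the arcs. Starting from $\delta_N=\delta'$ and $r_N=\delta'/2$, define
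\[
\delta_n=\lambda_n(\delta_{n+1}+\eps_n),\qquad r_n=\lambda_n(r_{n+1}+\eps_n).
\]
By \eqref{err}, $r_n<\delta_n=O(\delta^{5/4})$, so $\delta_n<\delta/4$ for small $\delta$. Let $T_n$ be the preimage under $L$ of the open $\delta_n$-neighbourhood of $\gamma_n$. Let $\Delta_n\subset T_n$ be the preimage of the closed disc of radius $r_n$ about the initial point of $\gamma_n$. The choice of the radii gives $f(\partial T_n)\cap T_{n+1}=\emptyset$ and, using Brouwer's fixed point theorem for the inclusion,
\begin{equation}\label{discs}
f(\partial\Delta_n)\cap\Delta_{n+1}=\emptyset,\qquad f(\Delta_n)\supset\Delta_{n+1}.
\end{equation}

Next let $s_n=a_{n+1}-a_n-\Lambda\in\{0,-1\}$. Choose $\eps_n'$ strictly larger than
\[
e^{-a_n/4}+\sup_{\Omega(a_n)\cup\Omega(a_n+2)}|h-s_n|.
\]
For large $\ell$, small $\delta$ and large $N$, we can arrange that $3C_0\sum\eps_n'<\alpha/16$. Put $w_N=\alpha/16$ and $w_n=w_{n+1}+3C_0\eps_n'$. For $n<N$, let $V_n$ and $V_n'$ be the sets given by Lemma~\ref{barrier} for $a=a_n$ and $a=a_n+2$, with $w=w_{n+1}$ and $\eps=\eps_n'$. Put
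\[
V_N=Z(a_N,w_N),\qquad V_N'=Z(a_N+2,w_N),\qquad Y_n=T_n\cup V_n.
\]
Since $L$ is close to the identity near the upward parts of the arcs, $Y_n\subset Z^*(a_n,w_n)$. For large $N$, we also have $U\subset Y_N$ and $\Delta^\circ\subset\Delta_N$. We claim that
\begin{equation}\label{chain}
f(\partial Y_n)\cap Y_{n+1}=\emptyset,\qquad f(\partial V_n')\cap V_{n+1}'=\emptyset.
\end{equation}
The second statement follows at once from Lemma~\ref{barrier}. For the first, take $\zeta\in\partial Y_n$ and consider three cases.
\begin{itemize}
\item If $y\ge7\alpha/8$, then $\zeta\in\partial V_n$, and Lemma~\ref{barrier}(b) applies.
\item If $\alpha/2\le y\le7\alpha/8$, then $\zeta\in\Omega(a_n)\setminus(V_n\cup T_n)$. Its image avoids $V_{n+1}$ by Lemma~\ref{barrier}(a). It avoids $T_{n+1}$ by the choice of $\delta_n$, since $\Psi_n$ is a translation here.
\item If $y<\alpha/2$, then $\zeta\in\partial T_n$. Its image avoids $T_{n+1}$, and is too low to lie in $V_{n+1}$.
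\end{itemize}

By \eqref{err}, the $L$-images of the orbits of points of $D_k\cup\hat\sigma_k$ stay within $O(\delta^{3/2})$ of their model orbits up to time $N$. Hence
\begin{equation}\label{H}
f^N(D_k\cup\hat\sigma_k)\subset H.
\end{equation}
Moreover, the $n$th iterate of the end of $\hat\sigma_k$ lies in $V_n'$, and its $N$th iterate is within $\delta/2$ of the base point of the fifth box. In the same way, since the model maps are translations on the left-hand part of the arcs,
\begin{equation}\label{tail}
f^N(Y_0\cap\{x\le x_0+1\})\subset\{u<X+x_0+2\}.
\end{equation}

\subsection*{Step 4: completing the induction}
When necessary, we show the stage by a superscript, as in $Y_0^k$. For $k\ge2$, we take $\delta$ so small that
\begin{equation}\label{link}
Y_0^k\cap C_k=\emptyset,\qquad\Delta_0^k\subset\Delta_k^*.
\end{equation}
The initial point of $J_k$ has only finitely many preimages under $f_k^{\nu_k}$ in the compact set $\Delta_0^1$. Cover them by disjoint open discs of diameter less than $1/k$. For small $\delta$ and large $N$, the image under $f^{\nu_k}$ of the rest of $\Delta_0^1$ has positive distance from $\Delta_0^k$. Consequently,
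\begin{equation}\label{light}
\operatorname{diam}P<1/k\quad\text{for connected }P\subset\Delta_0^1\text{ with }f^{\nu_k}(P)\subset\Delta_0^k.
\end{equation}

The windows lie in $\{|y|\ge\eta_k/2\}$, and $\eta_k/2=50\eta_{k+1}$. So, for small $\delta$ and large $N$, Cauchy's estimates give \eqref{lane} for $k+1$. The identity
\[
L_{k+1}-L_k=\sum_{n\ge0}(L_k\circ F_{k+1}-L_k\circ F_k)\circ F_{k+1}^n
\]
shows that $L_{k+1}$ is as close as we wish to $L_k$ on $D_{k+1}\cup J_{k+1}$. Thus (i)--(iii) hold for $k+1$. We also arrange that $|h_{k+1}-h_k|\le2^{-k}$ on $S$ outside the windows. Finally, we arrange that the projections to $\R$ of the upper windows of all the stages are at distance more than $2$ from one another. Each projection has length at most $W-4$.

The conclusions of stage $k$, including \eqref{far}, follow from Lemmas~\ref{barrier} and~\ref{exit} and from finitely many strict inequalities for $h$, $E$ and $f$ on compact sets. They therefore hold for all admissible pairs sufficiently close to $(h_{k+1},g_{k+1})$. Only the sets $V_n$ and $V_n'$ change with the pair. By choosing the later integers $N$ large enough, we obtain an admissible limit $(h,g)$ for which the conclusions of every stage hold.

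From now on, $f$ is the function given by this pair. It is real, has order $\rho$, and has all its zeros on the two rays. Since $|h|\le1$ on $S$ outside the windows, $f$ satisfies \eqref{mm}, by Lemma~\ref{minmod}.

\section{A singleton component of $I(f)$}\label{single}

We first find the unbounded curves from which the walls of our channels are made.

\begin{lemma}\label{Gamma}
For each $k$, there is a curve $\Gamma_k$ that is outgoing from $D_k$ and tends to $\infty$, such that $D_k\cup\Gamma_k$ does not meet $I(f)$.
\end{lemma}

\begin{proof}
By \eqref{H} and \eqref{R1}, $f^{N_k+1}$ maps $D_k\cup\hat\sigma_k$ into $D_{k+1}$. All these discs lie in one bounded set, so no orbit that meets one of them escapes.

Let $\Gamma$ be a compact curve outgoing from $D_{k+1}$. Join the $N$th iterate of the end of $\hat\sigma_k$ to the base point of the fifth box of stage $k$, by a segment in $H\cap V_N'$. Continue in $V_N'$ with the curve given by Lemma~\ref{exit}. By \eqref{chain}, and since $f\to\infty$ in each $V_n'$, we can lift this path successively to $V_{N-1}',\dots,V_0'$, starting at the iterates of the end of $\hat\sigma_k$.

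Append the last lift to $\hat\sigma_k$, and call the result $\mathcal L_k\Gamma$. This curve is outgoing from $D_k$, and $f^{N_k+1}$ maps it into $D_{k+1}\cup\Gamma$. If $\Gamma$ is extended, then $\mathcal L_k\Gamma$ can be extended by a lift of the added piece.

For $j\ge k$, let $\Gamma_k^j=\mathcal L_k\cdots\mathcal L_{j-1}\hat\sigma_j$. No point of this curve escapes. We may choose the lifts so that $\Gamma_k^{j+1}$ extends $\Gamma_k^j$ by a piece that $f^{\nu_j-\nu_k}$ maps into the set $V_0'$ of stage $j$. By \eqref{far}, this piece lies in $\{|z|>j\}$. So $\Gamma_k=\bigcup_j\Gamma_k^j$ has the required properties.
\end{proof}

Apply Lemma~\ref{exit}, with $\Gamma=\Gamma_{k+1}$, to the four narrow boxes of stage $k$. The resulting curves contain disjoint simple curves from the base points to $\infty$. These lie in $U$ and consist of non-escaping points. We call them the \emph{exits} of stage~$k$.

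\begin{proof}[Proof of Theorem~\ref{counter}]
By \eqref{discs}, \eqref{R2}, \eqref{link} and compactness, there is a point $p\in\Delta_0^1$ such that, for all $k$,
\[
f^{\nu_k+n}(p)\in\Delta_n^k\quad(0\le n\le N_k),\qquad f^{\nu_k+N_k}(p)\in Q_1^k.
\]
The sets $\Delta_n^k$ lie in $\{x>k\}$, so $p\in I(f)$. Let $P$ be the component of $I(f)$ that contains $p$, and put
\[
P_k=f^{\nu_k}(P),\qquad P_k'=f^{N_k}(P_k).
\]
These are connected subsets of $I(f)$.

First we show that
\begin{equation}\label{inY}
P_k\subset Y_0^k,\quad\text{for all }k.
\end{equation}
At stage $k$, the arc $\xi$ and its two exits form a Jordan curve through $\infty$ that lies in $U$ and avoids $I(f)$. The complement of $U$ is connected, so the side of this curve that contains $Q$ lies in $U$. Hence $P_k'\subset U\subset Y_N$. The connected set $f^n(P_k)$ meets $Y_n$, so \eqref{chain} gives $f^n(P_k)\subset Y_n$ for $n=N-1,\dots,0$ in turn. This proves \eqref{inY}.

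Next, $\partial'Q$, $\xi_1$, $\xi_2$ and the other two exits form a second Jordan curve through $\infty$. Let $G$ be its side that contains the interior of $Q$. The set $P_k'$ avoids the exits. It also avoids $\partial'Q\cup\xi_1\cup\xi_2$, because this arc is mapped into $C_{k+1}$, which is disjoint from $P_{k+1}$ by \eqref{inY} and \eqref{link}. Thus $P_k'\subset G$.

The far side of $Q$ is a crosscut of $G$. The part of $G$ beyond it has its boundary in $\{u>X+x_0+10\}$, and so lies in that region.

Now suppose that $z\in P_k$ has $x\le x_0+1$. By \eqref{inY} and \eqref{tail}, $f^{N_k}(z)$ is a point of $G$ with $u<X+x_0+2$. By \eqref{Q} and the previous paragraph, this point lies in $Q_2$. Then \eqref{R2} shows that $f^{N_k+1}(z)$ is a point of $P_{k+1}$ with $x<x_0+1$. Repeating the argument, we find that the orbit of $z$ returns infinitely often to a bounded set. This contradicts $z\in I(f)$.

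Hence no $P_k$ meets $\{x\le x_0+1\}$. By \eqref{R2} again, $P_k'$ avoids $Q_2$, which separates $Q_1$ from the rest of $G$. So $P_k'\subset Q_1\subset\Delta_N^k$, and \eqref{discs} gives $P_k\subset\Delta_0^k$ for every $k$. By \eqref{light}, we have $\operatorname{diam}P<1/k$ for all $k\ge2$. Therefore $P=\{p\}$.

Finally, if $\alpha=\pi/2$, then the conjugate function $-if(iz)$ has order~1 and only real zeros. This completes the proof.
\end{proof}

\end{document}
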